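\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\PG}{\mathrm{PG}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\id}{\mathrm{id}}

\title[Smallest blocking sets in planes of prime order]{Smallest nontrivial blocking sets in the projective plane of prime order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Blokhuis, a nontrivial blocking set in $\PG(2,p)$, $p$ an odd prime, has at least $3(p+1)/2$ points. We prove that for $p\geq 41$ the projective triangle is the only set attaining this bound. Together with the known results for smaller primes, this completes the classification: there are just two other examples, one for $p=7$ and one for $p=13$.
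\end{abstract}

\maketitle

\section{Introduction}

Let $\PG(2,p)$ be the projective plane over the field $\F_p$, where $p$ is an odd prime. A \emph{blocking set} is a set of points meeting every line, and it is \emph{nontrivial} if it contains no line. Blokhuis \cite{Bl} proved that a nontrivial blocking set has at least $3(p+1)/2$ points. The bound is attained by the \emph{projective triangle}
\[\{(0,1,-s),\ (-s,0,1),\ (1,-s,0) \mid s \text{ is zero or a square in } \F_p\}.\]
This set consists of the three vertices of a triangle and a triangular dual $3$-net on its sides, labeled by the cyclic group of nonzero squares.

The problem of describing all sets that attain the bound has been solved in special cases. If some line contains $(p+3)/2$ points of the set, then the set is said to be of \emph{R\'edei type}, and it is a projective triangle by a theorem of Lov\'asz and Schrijver \cite{LS}; see also \cite{Re,Ga}. Blocking sets with a slightly shorter line were studied in \cite{BPS}. Without such a hypothesis, Blokhuis, Brouwer and Wilbrink \cite{BBW} obtained the classification for $p<41$ with the aid of a computer. Besides the projective triangle, there is one example for $p=7$ and one for $p=13$. To our knowledge, the problem has remained open for all larger primes. Our main result settles it.

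\begin{theorem}\label{th:main}
Let $p\geq 41$ be a prime. Every nontrivial blocking set of size $3(p+1)/2$ in $\PG(2,p)$ is projectively equivalent to the projective triangle.
\end{theorem}

With \cite{BBW}, it follows that the same holds for every odd prime other than $7$ and $13$. The proof of Theorem \ref{th:main} uses no computer.

Our strategy has a parallel in the work of Korchm\'aros and Nagy \cite{KN} on light dual multinets. They attach collineation groups to the subnets along a long line, and show that overlapping subnets must share the fixed points of these groups. This leaves room for very few configurations, the triangular one among them. A blocking set carries no group labeling, so we first have to produce the collineations. Working in the dual plane, we find a canonical center, and hence an involutory homology, for each line of the configuration. The centers of concurrent lines turn out to be collinear. Lines sharing a center give rise to multinet-like configurations, which we exclude. A count then forces the R\'edei type.

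Some ingredients have earlier sources. The Wronskian argument in Lemma \ref{lm:center} goes back to \cite{Re,Bl}; what we add is the derivative transversal to the line. Over $\mathbb{C}$, arrangements of $3k$ lines with $k+1$ intersection points on each line were singled out by Hirzebruch \cite{Hi}; see \cite{Pa,dB} for the real case. Equation \eqref{eq:locus} and Lemma \ref{lm:polar} are analogues of the locus conditions of \cite{CFV} and of the Dunkl condition of \cite{CHL}. The balance conditions in Lemma \ref{lm:multinet} are modeled on the multinets of \cite{FY}. No result on real or complex arrangements is used.

Section 2 fixes the notation and recalls the results we need. In Section 3 we construct the centers, and in Section 4 we show that they are distinct. Section 5 gives two bounds for the number of triple points on a line. These are combined in Section 6, where Theorem \ref{th:main} is proved.

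\section{Notation, terminology and background on blocking sets}

\subsection{Covers} We work in the dual plane. A \emph{cover} is a set $\LL$ of lines of $\PG(2,p)$ such that each point is on at least one and at most $p$ of them. Covers are the duals of nontrivial blocking sets. The \emph{multiplicity} $m(X)$ of a point $X$ is the number of lines of $\LL$ through it. A point is \emph{multiple}, \emph{double}, \emph{triple} or \emph{heavy} if its multiplicity is at least $2$, equal to $2$, equal to $3$, or at least $4$, respectively. For $\ell\in\LL$, let $d_2(\ell)$, $d_3(\ell)$ and $d_*(\ell)$ be the numbers of double, triple and heavy points on $\ell$.

We identify points with vectors and lines with linear forms, both over $\F_p$. The derivative in the direction of a vector $r$ is denoted by $\partial_r$. Put
\[k=\frac{p+1}{2},\qquad F=\prod_{\ell\in\LL}\ell .\]

\subsection{Known results}

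\begin{proposition}\label{pr:known}
\begin{enumerate}[(i)]
\item (\cite{Bl}) A cover has at least $3k$ lines.
\item (\cite{LS}) A cover with $3k$ lines and a point of multiplicity $k+1$ is the dual of a projective triangle.
\item (Dickson; see \cite[II.8.27]{Hu}) A subgroup of $\mathrm{PGL}(2,p)$ of order prime to $p$ is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. \qed
\end{enumerate}
\end{proposition}

For the rest of the paper, $p\geq 41$ and $\LL$ is a cover with $3k$ lines and \emph{no point of multiplicity $k+1$}. By Proposition \ref{pr:known}(ii), it suffices to derive a contradiction.

\section{Centers and polars}

Let $\ell\in\LL$, and choose coordinates $(x,y,z)$ with $\ell=z$. The form $G=F/z$ vanishes at all points with $z=1$. Division with remainder gives
\begin{equation}\label{eq:UW}
G=(x^p-xz^{p-1})\,U+(y^p-yz^{p-1})\,W,
\end{equation}
with forms $U,W$ of degree $3k-1-p=k$. They are unique since $k<p$. Let $G_i,U_i,W_i$ denote the coefficients of $z^i$ in $G,U,W$, and put $f=xU_0+yW_0$.

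\begin{lemma}\label{lm:center}
The following hold.
\begin{enumerate}[(i)]
\item The line $\ell$ has exactly $k+1$ multiple points, and they are the zeros of $f$.
\item The Jacobian determinant $J$ of $U_0,W_0$ is a nonzero scalar multiple of $G_0/f$.
\item There is a unique point $r_\ell$ such that $\partial_{r_\ell}G=0$ on $\ell$. It is not on $\ell$, and $\partial_{r_\ell}U=\partial_{r_\ell}W=0$ on $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The binary form $G_0=x^pU_0+y^pW_0$ has degree $3k-1$. It splits over $\F_p$, with a zero of order $m(X)-1$ at each point $X\in\ell$. As $G_0$ and $f$ take the same values over $\F_p$, the multiple points of $\ell$ are zeros of $f$. If $f=0$, then $\LL\setminus\{\ell\}$ is a cover, against Proposition \ref{pr:known}(i). Thus $\ell$ has at most $k+1$ multiple points. Let $H$ be the quotient of $G_0$ by the product of its distinct linear factors. Then $\deg H\geq 2k-2$.

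Each partial derivative of $G$, restricted to $\ell$, vanishes to order at least $m(X)-2$ at $X$. Therefore, on $\ell$,
\[\nabla G=x^p\,\nabla U+y^p\,\nabla W\equiv 0\pmod H .\]
Taking cross products with $\nabla U$ and $\nabla W$, we see that $H$ divides the three components of $(\nabla U\times\nabla W)|_\ell$. These have degree $2k-2$, and the last one is $J$.

If $J=0$, then $U_0$ and $W_0$ are linearly dependent, because $k<p$. In that case $G_0$ is divisible by the $p$th power of a linear form, so some point has multiplicity $p+1$. This is impossible. Hence $\deg H=2k-2$, which proves (i) and (ii). Moreover, $(\nabla U\times\nabla W)|_\ell=H\,r_\ell$ for a constant vector $r_\ell$ with nonzero last coordinate.

Finally, for any vector $r$, the form $x^p\partial_rU+y^p\partial_rW$ vanishes on $\ell$ if and only if $\partial_rU$ and $\partial_rW$ do. This happens exactly when $r$ is a multiple of $r_\ell$.
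\end{proof}

We call $r_\ell$ the \emph{center} of $\ell$. Its defining property can be written as
\begin{equation}\label{eq:locus}
\sum_{b\in\LL\setminus\{\ell\}}\frac{b(r_\ell)}{b}=0\qquad\text{on }\ell .
\end{equation}
We fix one vector for each center, and scale the linear forms so that $\ell(r_\ell)=1$. Let $P_\ell=r_\ell\otimes\ell$ be the projection $Y\mapsto \ell(Y)\,r_\ell$.

\begin{lemma}\label{lm:counts}
Every point has multiplicity at most $k$. With sums taken over multiple points,
\begin{equation}\label{eq:counts}
\sum_{X\in\ell}(m(X)-3)=k-3\quad(\ell\in\LL),\qquad \sum_{X}(m(X)-3)=-3 .
\end{equation}
In particular, each line of $\LL$ has a heavy point.
\end{lemma}

\begin{proof}
A line of $\LL$ not through $X$ meets the lines through $X$ in $m(X)$ distinct multiple points. So $m(X)\leq k+1$, and equality is excluded by assumption. The first formula follows from $\sum_{X\in\ell}(m(X)-1)=3k-1$. Each line has $k-1$ points of multiplicity $1$, so there are $p^2+p+1-3k(k-1)=k^2+k+1$ multiple points. Their multiplicities add up to $3k(k+1)$, which gives the second formula.
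\end{proof}

\begin{lemma}\label{lm:polar}
For each multiple point $X$, there is a line $X^\perp$, not through $X$, which contains the centers of all lines of $\LL$ through $X$. On the corresponding $2$-dimensional subspace,
\begin{equation}\label{eq:dunkl}
\sum_{\ell\ni X}P_\ell=\frac{m(X)}{2}\,\id .
\end{equation}
If $X$ is a double point, then each of its two lines contains the center of the other.
\end{lemma}

\begin{proof}
Write $m=m(X)$, and let $X^\perp$ be the linear form $\sum_{b\not\ni X}b/b(X)$, where $b$ runs over $\LL$. Its value at $X$ is $3k-m=p+(k+1-m)$, which is nonzero in $\F_p$. For $b\ni X$, choose $e_b\in X^\perp$ such that $b=\det(e_b,\cdot\,)$ on $X^\perp$.

Fix $\ell\ni X$. In \eqref{eq:locus}, the terms with $b\ni X$ are proportional to each other, and they are the only terms with a pole at $X$. So they add up to zero, and so do the remaining terms. Evaluating the latter at $X$ gives $r_\ell\in X^\perp$. The vanishing of the former reads
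\begin{equation}\label{eq:harmonic}
\sum_{b\ni X,\ b\neq\ell}\frac{b(r_\ell)}{b(e_\ell)}=0,
\qquad\text{that is,}\qquad
r_\ell=\frac1{m-1}\sum_{b\ni X,\ b\neq\ell}\frac{e_b}{\ell(e_b)} .
\end{equation}
For $m=2$ this is the last assertion. In general, it expresses $(m-1)P_\ell$ as the sum over $b$ of the projections onto $e_b$ along $e_\ell$. The projections belonging to $(\ell,b)$ and $(b,\ell)$ add up to the identity, and \eqref{eq:dunkl} follows.
\end{proof}

We call $X^\perp$ the \emph{polar} of $X$.

\section{Lines with a common center}

A \emph{class} is the set of all lines of $\LL$ with a given center. The sum in \eqref{eq:dunkl} has rank $2$, so each multiple point lies on lines of at least two classes.

Let $M$ be the polar of a multiple point. Let $\SC_1,\dots,\SC_s$ be the classes whose centers $r_1,\dots,r_s$ lie on $M$, and put $\nu_i=|\SC_i|$. The multiple points with polar $M$ are called \emph{base points}. Two lines from different classes $\SC_i,\SC_j$ meet in a base point, and each line of $\LL$ through a base point belongs to some $\SC_i$. Let $\mu_i(X)$ be the number of lines of $\SC_i$ through $X$. For $\ell\in\SC_i$, put
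\[\lambda_\ell=\sum_{X}\ \sum_{c\in\SC_i,\ c\ni X}c ,\]
where $X$ runs over the base points on $\ell$.

\begin{lemma}\label{lm:multinet}
\begin{enumerate}[(i)]
\item The restriction of $\lambda_\ell$ to $M$ is the same for all $\ell\in\SC_i$.
\item Let $s\geq3$. For $\ell\in\SC_i$, the sum of $\mu_i(X)$ over the base points of $\ell$ is at most $\nu_i$. For each base point $X$, the ratio $\mu_i(X)/\nu_i$ does not depend on $i$. In particular, $m(X)\geq3$.
\item Let $s=2$. Then $\mu_1(X)=\mu_2(X)$ for each base point $X$. If $m(X)=4$, then no line of $\SC_1$ through $X$ contains $r_2$, and no line of $\SC_2$ through $X$ contains $r_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Summing \eqref{eq:dunkl} over the base points of $\ell\in\SC_i$ shows that
\begin{equation}\label{eq:sum}
r_i\otimes\lambda_\ell+\sum_{j\neq i}\sum_{b\in\SC_j}P_b\quad\text{is a scalar on }M .
\end{equation}
A scalar map of rank at most $1$ on $M$ is zero, so (i) follows.

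(ii) Let $T$ be the restriction to $M$ of $\sum_j\sum_{b\in\SC_j}P_b$. By \eqref{eq:sum}, each $r_i$ is an eigenvector of $T$. As $s\geq3$, the map $T$ is a scalar. Applying \eqref{eq:sum} again, we get $\lambda_\ell=\sum_{b\in\SC_i}b$ on $M$. Evaluation at $r_i$ gives
\[\sum_{X\in\ell}\mu_i(X)\equiv\nu_i\pmod p .\]
The left side is at most $(k+1)+(\nu_i-1)<\nu_i+p$, so it is at most $\nu_i$. Summing over $\ell\in\SC_i$ yields $\sum_X\mu_i(X)^2\leq\nu_i^2$, where $X$ runs over all base points. For $i\neq j$ we have $\sum_X\mu_i(X)\mu_j(X)=\nu_i\nu_j$. Hence, over the rationals,
\[\sum_X\Bigl(\frac{\mu_i(X)}{\nu_i}-\frac{\mu_j(X)}{\nu_j}\Bigr)^2\leq0 .\]

(iii) Apply \eqref{eq:dunkl} to $r_1$. We obtain $2\mu_1(X)\equiv m(X)\pmod p$, whence $\mu_1(X)=\mu_2(X)$. We also obtain $\sum c(r_1)=0$, where $c$ runs over the lines of $\SC_2$ through $X$. If there are two such lines and one contains $r_1$, then both do. This is impossible, since $X\neq r_1$. The other statement follows by symmetry.
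\end{proof}

\begin{lemma}\label{lm:concurrent}
A class of concurrent lines consists of a single line.
\end{lemma}

\begin{proof}
Suppose that all lines of the class $\SC_1$ pass through $Y$, and take distinct $\ell,\ell'\in\SC_1$. Let $M$ be the polar of a multiple point of $\ell$ other than $Y$. Let $N$ and $N'$ be the numbers of base points other than $Y$ on $\ell$ and $\ell'$. Then $1\leq N\leq k$, and Lemma \ref{lm:multinet}(i) gives $N\ell=N'\ell'$ on $M$. Thus $\ell$ and $\ell'$ meet on $M$, that is, $M$ is the line $r_1Y$.

So all $k$ multiple points of $\ell$ other than $Y$ have this polar, and $\mu_1=1$ at each of them. If $s\geq3$, then $k\leq\nu_1<m(Y)$ by Lemma \ref{lm:multinet}(ii). If $s=2$, then these $k$ points are double, and \eqref{eq:counts} gives $m(Y)=2k$. Both cases contradict Lemma \ref{lm:counts}.
\end{proof}

\begin{proposition}\label{pr:distinct}
Distinct lines of $\LL$ have distinct centers.
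\end{proposition}

\begin{proof}
Case 1: Some class $\SC_1$ has just one line. Let $\SC_2$ be any other class, and put $M=r_1r_2$. If $s\geq3$, then $\mu_2(X)=\nu_2$ at every base point, by Lemma \ref{lm:multinet}(ii). If $s=2$, then all base points are double, so all lines of $\SC_2$ contain $r_1$. Either way $\SC_2$ is concurrent, and $\nu_2=1$ by Lemma \ref{lm:concurrent}.

Case 2: No class has just one line. Then no class is concurrent. We show that, for each polar $M$, the sum of $m(X)-3$ over the base points is nonnegative. This contradicts \eqref{eq:counts}.

For $s\geq3$ the claim is clear, so let $s=2$ and write $\mu=\mu_1=\mu_2$. On each line of $\SC_2$, the values of $\mu$ at the base points add up to $\nu_1$. Let $\SC_1^*$ consist of the lines of $\SC_1$ through $r_2$, and $\SC_2^*$ of the lines of $\SC_2$ through $r_1$. By Lemma \ref{lm:polar}, each double base point is on a line of $\SC_1^*$ and on a line of $\SC_2^*$.

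There is a line in $\SC_2\setminus\SC_2^*$. It meets the lines of $\SC_1^*$ in distinct base points. These are not double, so they have $\mu\geq3$ by Lemma \ref{lm:multinet}(iii). Hence $|\SC_1^*|\leq\nu_1/3$.

Now take $b\in\SC_2^*$. It has at most $\nu_1/3$ double base points. Its other base points have $\mu\geq3$, so they satisfy $m(X)-3=2\mu(X)-3\geq\mu(X)$. Thus the base points of $b$ contribute at least $2\nu_1/3-\nu_1/3>0$ to the sum. Distinct lines of $\SC_2^*$ have no base point in common, and the base points on none of them are heavy. This proves the claim.
\end{proof}

\section{Lines with many triple points}

In this section we fix $\ell\in\LL$, and write $d_2,d_3,d_*$ for $d_2(\ell),d_3(\ell),d_*(\ell)$.

\begin{lemma}\label{lm:triple}
\begin{enumerate}[(i)]
\item The numbers $m(X)-1$, for $X\in\ell$ with $m(X)\geq3$, are all squares or all nonsquares in $\F_p$.
\item If $Y\in\ell$ is heavy, then $d_3\leq2(k+1-m(Y))$.
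\item $3d_3\leq2k-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose any point of $\ell$ as the point at infinity, and set $y=1$. Put $g=U_0$, $H=G_0/f$ and $A=fH'/H$. Then $G_0=(x^p-x)g+f$. Since $W_0=f-xg$, Lemma \ref{lm:center}(ii) gives
\begin{equation}\label{eq:wronski}
g^2+fg'-gf'=cH,\qquad H=1+g\,\frac{x^p-x}{f},
\end{equation}
with a constant $c\neq0$. Therefore $(fH/g)'=(W_0/g)'=-cH/g^2$, that is,
\begin{equation}\label{eq:first}
g(f'+A)-fg'=-c .
\end{equation}
Adding this to \eqref{eq:wronski}, we get $f(g+A)=c(x^p-x)$, and so
\begin{equation}\label{eq:second}
\bigl(f(g+A)\bigr)'=-c .
\end{equation}

At a finite point of multiplicity $m\geq3$ we have $f=H=0$. So $g=f'\neq0$ there by \eqref{eq:wronski}, while $A=(m-2)f'$. Now \eqref{eq:first} gives
\[(m-1)\,g^2=-c\]
at this point. Taking the point at infinity of multiplicity $1$, we obtain (i). If instead it is $Y$, then $\deg G_0=3k-m(Y)$, so $\deg g=k+1-m(Y)\geq1$. The triple points are roots of $2g^2+c$, and (ii) follows.

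For (iii), let the point at infinity have multiplicity $1$ again. Write
\[A=f'+f\phi,\qquad g=f'+f\psi .\]
Here $\phi=\sum(m(X)-3)/(x-x_X)$, summed over the multiple points $X=(x_X,1,0)$ of $\ell$. The function $\psi$ has at most simple poles, and only at double points. Put $\sigma=\phi+\psi$ and $\rho=\phi'+2\psi'-\phi\psi$. Equations \eqref{eq:first} and \eqref{eq:second} become
\begin{align*}
2f'^2-ff''+\sigma ff'+(\phi\psi-\psi')f^2&=-c,\\
2f'^2+2ff''+2\sigma ff'+\sigma'f^2&=-c .
\end{align*}
Their difference gives
\begin{equation}\label{eq:lin}
3f''+\sigma f'+\rho f=0 .
\end{equation}
Differentiate the second equation, substitute $6f'f''+2\sigma f'^2=-2\rho ff'$, and divide by $f$. The result is
\begin{equation}\label{eq:lin2}
2f'''+2\sigma f''+(4\sigma'-2\rho)f'+\sigma''f=0 .
\end{equation}
At a triple point, $\phi$ and $\psi$ are regular and $f=0\neq f'$. By \eqref{eq:lin} and its derivative, $3f''=-\sigma f'$ and $3f'''=(\sigma^2/3-\sigma'-\rho)f'$ there. Substitution in \eqref{eq:lin2} shows that
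\[\alpha=15\sigma'-12\rho-2\sigma^2=3\phi'-9\psi'-2\phi^2+8\phi\psi-2\psi^2\]
vanishes at every triple point.

At a heavy point of multiplicity $m$, the function $\alpha$ has a double pole with coefficient $-(m-3)(2m-3)$. This is nonzero in $\F_p$, since $4\leq m\leq k$. Hence $\alpha\neq0$.

At infinity, $\phi=(k-3)/x+\phi_1/x^2+\cdots$ and $\psi=-k/x+\psi_1/x^2+\cdots$. Since $k=1/2$ in $\F_p$, the coefficients of $x^{-2}$ and $x^{-3}$ in $\alpha$ are
\[\tfrac{15}2-\tfrac92-\tfrac{25}2+10-\tfrac12=0,\qquad(-6+10-4)\phi_1+(18-20+2)\psi_1=0 .\]
So $\alpha$ vanishes to order at least $4$ at infinity. It has at most $k+1-d_3$ poles, each of order at most $2$. Counting its zeros gives $d_3\leq2(k+1-d_3)-4$.
\end{proof}

Let $s_\ell$ be the involutory homology with axis $\ell$ and center $r_\ell$. We call $\ell$ \emph{symmetric} if $s_\ell$ preserves $\LL$.

\begin{lemma}\label{lm:symmetric}
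If $\ell$ is not symmetric, then $2d_3+\min\{d_2,6\}\leq k$.
\end{lemma}

\begin{proof}
Choose coordinates with $\ell=z$ and $r_\ell=(0,0,1)$, so that $s_\ell$ is the map $z\mapsto-z$. As $G$ is not even in $z$, there is a least odd $j\leq k$ with $(U_j,W_j)\neq(0,0)$. By Lemma \ref{lm:center}(iii), $j\geq3$. Put $f_j=xU_j+yW_j$, a form of degree $k+1-j$. If $f_j=0$, write $(U_j,W_j)=(yu,-xu)$, where $u\neq0$ has degree $k-j-1$. Up to scalars, $f_j$ and $u$ are not affected by linear changes of $x,y$ or by scaling $z$.

Given a multiple point $X\in\ell$, we may thus assume that $X=(0,1,0)$ and that $X^\perp$ is the line $y=0$. Setting $y=1$ in \eqref{eq:UW}, we get
\begin{equation}\label{eq:field}
F=(x^p-x)v_2-(z^p-z)v_1,\qquad v=(v_1,v_2)=(xU+W,\ zU).
\end{equation}
This is the only such expression with $\deg v_i<p$. So $v$ transforms as a vector field, up to a scalar, under linear changes of $x,z$ over $\F_p$.

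If $X$ is double, its other line is $x=0$. Then $v_1(0,z)=0$, so $f_j$ vanishes at $X$.

Let $X$ be triple. By \eqref{eq:harmonic}, after scaling $z$, its other two lines are $x=\pm z$, with centers $(\mp3,0,1)$. Use \eqref{eq:field} and Lemma \ref{lm:center}(iii) for the line $x=z$, in the coordinates $x+3z$ and $x-z$. This gives
\begin{equation}\label{eq:conditions}
v_1-v_2=0,\qquad(-3\partial_x+\partial_z)(v_1+3v_2)=0\qquad\text{on the line }x=z .
\end{equation}
The mirror images of these conditions hold on $x=-z$. Hence \eqref{eq:conditions} also holds for the field $o=(o_1,o_2)$, where $o_1$ is the part of $v_1$ odd in $z$, and $o_2$ is the part of $v_2$ even in $z$. It then holds for each homogeneous part of $o$. We have
\[o_1\equiv z^jf_j\pmod{z^{j+2}},\qquad o_2\equiv z^{j+1}U_j\pmod{z^{j+3}} .\]

The part of degree $j$ is a multiple of $(z^j,0)$, so it vanishes by the first condition. By the same condition, the part of degree $j+1$ has the form $\beta(xz^j,z^{j+1})$. The second condition gives $4j\beta=0$. Thus $f_j$ vanishes to order at least $2$ at $X$, and $U_j(X)=0$. If $f_j=0$, then the part of degree $j+2$ has the form $\beta(z^{j+2},xz^{j+1})$, and the second condition gives $4(j-1)\beta=0$. In this case $u$ vanishes to order at least $2$ at $X$.

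Case 1: $f_j\neq0$. Counting the zeros of $f_j$ gives $2d_3+d_2\leq k-2$.

Case 2: $f_j=0$ and $j\geq5$. Counting the zeros of $u$ gives $2d_3\leq k-6$.

Case 3: $f_j=0$ and $j=3$. Then $G_3=(x^py-xy^p)u$. At a point of multiplicity $m$, the form $G_3$ vanishes to order at least $m-4$, so $u$ vanishes to order at least $m-5$. By \eqref{eq:counts}, the heavy points account for at least $k-3+d_2-2d_*$ zeros of $u$. Therefore
\[2d_3+(k-3+d_2-2d_*)\leq k-4 .\]
As $d_*=k+1-d_2-d_3$, this reads $4d_3+3d_2\leq2k+1$. It follows that $2d_3+d_2\leq k$.
\end{proof}

\section{Symmetric lines and the classification}

\begin{lemma}\label{lm:parity}
If $\ell$ is symmetric and $m(r_\ell)\geq2$, then $k$ is odd and $m(r_\ell)$ is even.
\end{lemma}

\begin{proof}
Let $b\in\LL$ pass through $r_\ell$. The involution $s_\ell$ permutes the $k+1$ multiple points of $b$, and fixes exactly two of them, namely $r_\ell$ and $b\cap\ell$. So $k$ is odd. Also, $s_\ell$ fixes exactly $m(r_\ell)+1$ of the $3k$ lines of $\LL$, so $m(r_\ell)$ is even.
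\end{proof}

By Lemma \ref{lm:polar}, we have $d_2(\ell)\leq m(r_\ell)$ for every $\ell\in\LL$. Put
\[n(\ell)=d_2(\ell)+d_*(\ell)=k+1-d_3(\ell),\qquad w(\ell)=n(\ell)+3\bigl(\max\{m(r_\ell),4\}-d_2(\ell)\bigr).\]
Lemma \ref{lm:triple}(iii) and $k\geq21$ give
\begin{equation}\label{eq:n}
w(\ell)\geq n(\ell)\geq\frac{k+5}{3}>8 .
\end{equation}

\begin{lemma}\label{lm:budget}
With $Y$ running over the heavy points that are not centers,
\[\sum_{\ell\in\LL}\bigl(w(\ell)-12\bigr)+3\sum_Y\bigl(m(Y)-4\bigr)=-12 .\]
\end{lemma}

\begin{proof}
Let $X$ run over all heavy points. By \eqref{eq:counts}, the number of double points is $3+\sum_X(m(X)-3)$. Hence
\[\sum_\ell\bigl(d_*(\ell)-2d_2(\ell)\bigr)=\sum_Xm(X)-12-4\sum_X(m(X)-3)=-12-3\sum_X(m(X)-4).\]
By Proposition \ref{pr:distinct}, $\sum_\ell(\max\{m(r_\ell),4\}-4)$ is the sum of $m(X)-4$ over the heavy points that are centers. The formula follows.
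\end{proof}

Call $\ell$ \emph{deficient} if $w(\ell)<12$, and call $12-w(\ell)$ its \emph{deficiency}.

\begin{lemma}\label{lm:deficient}
We have $p\in\{41,53\}$. Each deficient line $\ell$ is symmetric, $d_2(\ell)=m(r_\ell)$ is even and at least $4$, and all heavy points of $\ell$ have odd multiplicity.
\end{lemma}

\begin{proof}
Deficient lines exist by Lemma \ref{lm:budget}. Let $\ell$ be one. By \eqref{eq:n}, we have $k\leq28$, $w(\ell)=n(\ell)$ and $d_2(\ell)=m(r_\ell)\geq4$. Since $d_3(\ell)\geq k-10$, we get $2d_3(\ell)+4>k$. So $\ell$ is symmetric by Lemma \ref{lm:symmetric}. Lemma \ref{lm:parity} shows that $m(r_\ell)$ is even and $k$ is odd. As $2k-1$ is prime, this leaves $k=21$ and $k=27$.

All lines of $\LL$ through $r_\ell$ meet $\ell$ in double points. Hence, among the lines of $\LL$ through a heavy point of $\ell$, the involution $s_\ell$ fixes only $\ell$. Their number is therefore odd.
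\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
It remains to exclude $p=41$ and $p=53$. To each heavy point $Y$ of odd multiplicity $m$ we assign the \emph{credit}
\[\gamma(Y)=\begin{cases}w(b)-12&\text{if }Y=r_b\text{ for some }b\in\LL,\\3(m-4)&\text{otherwise.}\end{cases}\]
In the first case $b$ is not symmetric, by Lemma \ref{lm:parity}. So $2n(b)\geq k+2+\min\{d_2(b),6\}$ by Lemma \ref{lm:symmetric}. Since $w(b)=n(b)+3(m-d_2(b))$ and $d_*(b)\geq1$, we obtain
\begin{equation}\label{eq:credit}
2w(b)\geq k+2+\min\{m,6\},\qquad w(b)\geq m+1 .
\end{equation}
In particular, all credits are positive. By Lemma \ref{lm:budget}, the sum of all deficiencies exceeds the sum of all credits.

Divide the credit of each point equally among the deficient lines through it. We show that every deficient line $\ell$ receives at least its deficiency $\delta=12-n(\ell)$. This gives the desired contradiction.

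Case 1: $p=53$, $k=27$. By \eqref{eq:n}, $n(\ell)=11$ and $\delta=1$. As $d_2(\ell)$ is even, $d_*(\ell)$ is odd. A single heavy point would have multiplicity $k+d_2(\ell)>k$ by \eqref{eq:counts}, so $d_*(\ell)\geq3$.

Let $Y\in\ell$ be heavy, of multiplicity $m$. If $Y$ is a center, then \eqref{eq:credit} gives $\gamma(Y)\geq5$ for $m=5$, and $\gamma(Y)\geq\max\{6,m-11\}$ for $m\geq7$. Thus $\gamma(Y)\geq m/3$, and this also holds if $Y$ is not a center. So $\ell$ receives at least $1/3$ from each of at least three points.

Case 2: $p=41$, $k=21$. Here $\delta\leq3$ and $d_3(\ell)\geq11$. By Lemma \ref{lm:triple}(ii), the heavy points of $\ell$ have multiplicity at most $16$. The number $2$ is a square modulo $41$, while $6$, $12$ and $14$ are not. By Lemma \ref{lm:triple}(i), these multiplicities are therefore $5$, $9$ or $11$. Summing over the heavy points of $\ell$ and using \eqref{eq:counts}, we find
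\[\sum_Y(m(Y)-5)=18+3d_2(\ell)-2n(\ell)\geq6+2\delta\geq4\delta .\]
So $\ell$ has a point of multiplicity $11$, or at least $\delta$ points of multiplicity $9$.

Let $Y$ be such a point, of multiplicity $m$. By \eqref{eq:credit}, $\gamma(Y)\geq3$. The deficient lines through $Y$ induce distinct involutions on the pencil with vertex $Y$. These generate a subgroup of $\mathrm{PGL}(2,41)$ preserving a set of $m$ lines, so its order is prime to $41$. All orbits of $A_4$, $S_4$ and $A_5$ on the projective line have even size. Since $m$ is odd, Proposition \ref{pr:known}(iii) shows that the subgroup is dihedral of order $2e$ with $e$ odd, where $e=1$ is allowed. It has $e$ involutions, and $e$ divides $40$ or $42$.

If $e>1$, its orbits have size $e$ or $2e$, except for the pair of fixed points of its cyclic subgroup of order $e$. This pair is defined over $\F_{41}$ only if $e\mid40$. Hence either $e\mid m$, or $e$ divides both $m-2$ and $40$. It follows that $e=1$ for $m=11$, and $e\leq3$ for $m=9$.

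Thus $\ell$ receives at least $3$ from a point of multiplicity $11$, and at least $1$ from each point of multiplicity $9$. In either case it receives at least $\delta$.
\end{proof}

\end{document}
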